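# Optimal corrector estimates in the stochastic homogenization of Bellman equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fully nonlinear uniformly elliptic equations in random media, the best known homogenization rate is algebraic with a small unspecified exponent. We prove the optimal rate for the approximate correctors of convex equations, in every dimension $d\ge2$, without assuming that the nonlinearity is differentiable. For random checkerboards the result holds at every Hessian. For general local functions of an i.i.d. field it holds away from the corners of the effective operator, and we show that a corner can occur only if homogenization is uniform over almost all realizations.

## 1. Introduction

### Setting

Let $d\ge2$, and let $\mathbb S$ be the space of symmetric $d\times d$ matrices with inner product $A:B=\operatorname{tr}(AB)$. Fix $\Lambda>1$ and $\ell\ge1$, and put
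$$\mathcal A=\{a\in\mathbb S: I\le a\le\Lambda I\},\qquad \mathcal P^+(N)=\max_{a\in\mathcal A}a:N,\qquad \mathcal P^-(N)=\min_{a\in\mathcal A}a:N.$$
Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d., with shifts $\tau_z$. Throughout, $F(M,x,\omega)$ is measurable and satisfies the following.

* **(A1)** $F$ is convex in $M$, and $\mathcal P^-(N)\le F(M+N,x)-F(M,x)\le\mathcal P^+(N)$.
* **(A2)** $|F(0,x)|\le\Lambda$ and $|F(M,x)-F(M,y)|\le\Lambda(1+|M|)|x-y|$.
* **(A3)** $F(M,x+z,\omega)=F(M,x,\tau_z\omega)$, and $F(M,x,\cdot)$ depends only on the $\omega_z$ with $|z-x|<\ell$.

The main examples are the Bellman operators $\sup_\alpha\big(a_\alpha(x):M+f_\alpha(x)\big)$ of stochastic control. A *random checkerboard* is an operator
$$F(M,x,\omega)=\sum_z\chi(x-z)F_{\omega_z}(M),$$
where the $F_\xi$ are convex operators with common ellipticity constants and bounded $F_\xi(0)$, and $\chi\ge0$ is Lipschitz and compactly supported with $\sum_z\chi(\cdot-z)=1$.

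By [CSW], $F$ homogenizes to a deterministic operator $\bar F$, which also satisfies (A1). For $R\ge1$, the *approximate corrector* $\phi_R=\phi_R(\cdot\,;M)$ is the bounded solution of
$$R^{-2}\phi_R=F(M+D^2\phi_R,x)-\bar F(M)\quad\text{in }\mathbb R^d.$$
Homogenization says that $e_R:=R^{-2}\phi_R\to0$. The problem is to find the rate. The central limit scale is
$$\mathcal E(R)=\begin{cases}R^{-d/2},&d=2,3,\\ R^{-2}(\log R)^{1/2},&d=4,\\ R^{-2},&d\ge5.\end{cases}$$

### Previous results

For nonlinear $F$, Caffarelli and Souganidis [CS] proved a subalgebraic rate. Armstrong and Smart [AS] proved a rate $R^{-\alpha}$ with a small, nonexplicit $\alpha(d,\Lambda)>0$. To my knowledge this is still the best result, even for convex checkerboards in the plane.

For linear equations, Armstrong and Lin [AL] obtained the rate $\mathcal E(R)$, with an extra logarithm when $d=2$. Guo and Tran [GT1, GT2] developed a sharp theory for balanced random walks. The further advances in [AFL, GST, HM] also concern linear equations. For nonlinear equations in divergence form, see [AFK] and the optimal rates of [FN]. Those works use differentiability of the nonlinearity.

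### New results

Write $X=\mathcal O(\theta)$ if $\|X\|_{L^p(\mathbb P)}\le Cp^C\theta$ for all $p\ge1$. Equivalently, $X/\theta$ has a bounded stretched exponential moment.

Call $M$ a *corner* if the subdifferential $\partial\bar F(M)$ contains two non-proportional matrices. Since $\bar F$ is convex, the set of corners has measure zero.

**Theorem 1 (optimal rate).** If $M$ is not a corner, then $e_R(x;M)=\mathcal O(\mathcal E(R))$. For a given law, the constants are uniform in $x\in\mathbb R^d$, in $R\ge2$, and in $M$ in any compact set without corners.

**Theorem 2 (corners are rigid).** If $M$ is a corner, then
$$\lim_{R\to\infty}\ \operatorname*{ess\,sup}_\omega\ \sup_x|e_R(x;M)|=0.$$

**Corollary 3.** For every random checkerboard and **every** $M$, we have $e_R(x;M)=\mathcal O(\mathcal E(R))$. Moreover, $M$ is not a corner unless $F_{\omega_0}(M)$ is almost surely constant.

The rate $\mathcal E(R)$ is attained in every dimension (Section 7). The constants above depend on the law, and the next theorem shows that for $d\ge3$ this cannot be avoided in general.

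**Theorem 4 (the best universal exponent).** For every $M$, we have $e_R(x;M)=\mathcal O(R^{-1})$, with constants depending only on $d,\Lambda,\ell$ and a bound for $|M|$. For every $d\ge2$ and $\theta>1$, there are $\Lambda,\ell$ for which this statement is false with $R^{-\theta}$ in place of $R^{-1}$.

In particular, when $d=2$ the optimal rate holds for all laws and all $M$.

**Corollary 5.** Let $U$ be smooth and bounded, $\theta\in(0,1]$, and $\bar u\in C^{2,\theta}(\overline U)$. Let $u^\varepsilon$ solve $F(D^2u^\varepsilon,x/\varepsilon)=\bar F(D^2\bar u)$ in $U$, with $u^\varepsilon=\bar u$ on $\partial U$. Then
$$\sup_U|u^\varepsilon-\bar u|=\mathcal O\big(\varepsilon^{\theta/(1+\theta)}\big).$$
If $D^2\bar u(\overline U)$ contains no corner, the error is $\mathcal O\big(\mathcal E(R)+(\varepsilon R)^\theta\big)$ for every $R\in[2,1/\varepsilon]$.

I do not claim that the Dirichlet exponents or the stochastic integrability are optimal. At a corner of a law that is not a checkerboard, only the rate $R^{-1}$ is proved.

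### Method

The starting point is the scheme of Guo and Tran [GT1], which builds on [AL] and [GO]. A suboptimal homogenization rate gives sharp Green function bounds above a random radius, and the Efron–Stein inequality turns these into the optimal rate.

Here the relevant Green function belongs to the optimal control. Its coefficients are discontinuous and depend on the whole environment, so the linear theory does not apply. There are two new steps.

1. By convexity, correctors at nearby Hessians are one-sided correctors for the optimal control. Away from corners, this suffices for sharp Green function bounds (Section 5).
2. At a corner, the far field of a local change of the environment solves two different constant-coefficient equations. It therefore cannot resemble a fundamental solution, and this forces rigidity (Section 6).

## 2. Tools

Constants depend on $d,\Lambda,\ell$ and a bound $K$ for $|M|$, unless stated otherwise. "Stationary" refers to integer shifts. The letter $a$ denotes a measurable $\mathcal A$-valued field, which may change from line to line. By (A1), any difference $F(D^2u,x)-F(D^2v,x)$ has the form $a:D^2(u-v)$.

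For small $c$, the barriers $b(y)=\exp\big(\pm c\sqrt{1+|y-x|^2/R^2}\big)$ satisfy $|a:D^2b|\le b/(2R^2)$. Hence, if $u\in C^2(\mathbb R^d)$ has polynomial growth and $R^{-2}u-a:D^2u\le f$, then
$$R^{-2}u\le\sup f,\qquad R^{-2}u(x)\le C\sup_y e^{-c|x-y|/R}f_+(y).\tag{2.1}$$

We use the ABP, Krylov–Safonov and Evans–Krylov estimates from [CC]. We also use the Schauder estimate [CC, Theorem 8.1]: for some $\gamma\in(0,1)$, solutions of $F(M+D^2u,x)=f$ satisfy
$$\|D^2u\|_{C^\gamma(B_\ell)}\le C\big(1+\|u\|_{L^\infty(B_{2\ell})}+\|f\|_{C^\gamma(B_{2\ell})}\big).\tag{2.2}$$
Thus $\phi_R\in C_b^2(\mathbb R^d)$ and $\|e_R(R\,\cdot)\|_{C^\gamma(\mathbb R^d)}\le C$.

For $r<R$, the function $w=\phi_R-\phi_r$ solves
$$R^{-2}w-a:D^2w=(1-r^2/R^2)\,e_r.\tag{2.3}$$
By comparison, $e_R$ is $C$-Lipschitz in $\log R$ and in $M$.

**Lemma 2.1.** There is $q_0(d,\Lambda)>d/(d-1)$ with the following property. For every $a$ and $R$, there is a measure $\mu=g\,dx\ge0$ such that
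$$v(0)=\int(R^{-2}v-a:D^2v)\,d\mu\qquad(v\in C_b^2),\tag{2.4}$$
$$\|e^{c|x|/R}g\|_{L^q}\le CR^{2-d+d/q}\qquad(1\le q\le q_0).\tag{2.5}$$

*Proof.* Rescale to $R=1$, and first let $a$ be smooth. Fabes and Stroock [FS] proved that the Dirichlet Green function of a fixed ball satisfies $\sup_x\|G(x,\cdot)\|_{L^{q_0}}\le C$, independently of the smoothness of $a$.

Let $u$ be the bounded solution of $u-a:D^2u=f$, where $f\ge0$ is smooth and supported in $B_1(y)$. The barrier gives $u(x)\le Ce^{-c|x-y|}\sup u$. Applying [FS] in a large fixed ball around $y$ gives $\sup u\le\frac12\sup u+C\|f\|_{q_0'}$. So $u(0)\le Ce^{-c|y|}\|f\|_{q_0'}$, and duality yields (2.5).

For general $a$, mollify and take a weak $L^{q_0}$ limit of the densities. The identity (2.4) passes to the limit, because the coefficients converge boundedly almost everywhere and the tails are uniformly small. ∎

The next lemma is Evans's perturbed test function argument [E].

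**Lemma 2.2.** Let $G_n(P,x)$ be nondecreasing in $P$, and let $G$ be continuous. Let $U_n\in C^2$ satisfy $U_n\to U$ and $G_n(D^2U_n,\cdot)\to0$ locally uniformly on an open set. Suppose that for a dense set of $N$ there are $\zeta_n\in C^2$ with $\zeta_n\to0$ and $G_n(N+D^2\zeta_n,\cdot)\to G(N)$ locally uniformly. Then $G(D^2U)=0$ in the viscosity sense.

*Proof.* Suppose $U-Q$ has a strict local minimum, where $Q$ is quadratic with such a Hessian $N$. Then $U_n-Q-\zeta_n$ has a nearby local minimum, at which $G_n(D^2U_n,\cdot)\ge G_n(N+D^2\zeta_n,\cdot)$. Hence $G(N)\le0$. Maxima are treated in the same way. ∎

We also need a one-sided moment inequality, in the spirit of [BBLM]. Let $\omega^z$ be $\omega$ with the coordinate $z$ independently resampled.

**Lemma 2.3.** Let $Z(\omega)$ be bounded, and put $W^2=\sum_z(Z(\omega)-Z(\omega^z))_+^2$. Then $\|Z-\mathbb EZ\|_p\le2p\|W\|_p$ for $p=2,4,8,\dots$

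*Proof.* Assume $\mathbb EZ=0$ and put $n_p=\|Z\|_p$. The Efron–Stein inequality and exchangeability give
$$\operatorname{Var}h(Z)\le\sum_z\mathbb E\Big[\big(h(Z(\omega))-h(Z(\omega^z))\big)^2\mathbf 1_{Z(\omega)>Z(\omega^z)}\Big].$$
Taking $h(s)=s$ gives $n_2\le\|W\|_2$. Taking $h(s)=|s|^p$ and using Hölder's inequality gives
$$n_{2p}^{2p}\le n_p^{2p}+p^2\big(n_{2p}+\|W\|_{2p}\big)^{2p-2}\|W\|_{2p}^2.$$
If $n_{2p}\ge4p\|W\|_{2p}$, the last term is at most $\frac12n_{2p}^{2p}$. So $n_{2p}\le\max(2n_p,4p\|W\|_{2p})$, and induction finishes the proof. ∎

## 3. The homogenization radius

Our only quantitative input is [AS, Theorem 1], applied with quadratic boundary data after rescaling the range of dependence. It gives $\alpha\in(0,1]$ such that, for $|M|\le K+1$ and $L\ge1$, the solution of $F(M+D^2v,x)=\bar F(M)$ in $B_L$ with $v=0$ on $\partial B_L$ satisfies
$$\mathbb P\big(\sup|v|>CL^{2-\alpha}\big)\le Ce^{-cL}.\tag{3.1}$$

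**Proposition 3.1.** There are $\beta\in(0,1)$ and a random $\frac1{100}$-Lipschitz function $\mathcal X:\mathbb R^d\to[2\ell,\infty)$, with $\mathcal X(y)=\mathcal O(1)$ uniformly in $y$, such that the following holds almost surely. For all $y$, all $|M|\le K$ and all $R\ge r\ge\mathcal X(y)$,
$$\sup_{B_R(y)}|e_R|\le R^{-2\beta},\qquad \inf_{\lambda\text{ affine}}\ \sup_{B_r(y)}|\phi_R-\lambda|\le Cr^{2-\beta}.\tag{3.2}$$
Moreover, for all $R\ge1$,
$$\|D^2\phi_R\|_{C^\gamma(B_\ell(y))}\le C\mathcal X(y)^2.\tag{3.3}$$

*Proof.* **Step 1: the radius.** Take $L=r^{1+\alpha/4}$ in (3.1). The function $w=\phi_r-v$ solves $r^{-2}w-a:D^2w=-r^{-2}v$ in $B_L$, and $|w|\le Cr^2$ on $\partial B_L$. For large $r$, the barriers give
$$\sup_{B_{2r}}|e_r|\le Cr^{-2}L^{2-\alpha}+Ce^{-cL/r}\le Cr^{-\alpha/2}$$
outside an event of probability $Ce^{-cr}$.

Set $\beta=\alpha/8$. Take a union bound over integers $r$ and a $1/r$-net of matrices, and use the Lipschitz dependence on $(\log r,M)$. This yields $\mathcal X_0\ge0$ with an exponential tail such that $\sup_{B_{2r}}|e_r|\le r^{-2\beta}$ for all real $r\ge\mathcal X_0$ and all $|M|\le K+1$. Put
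$$\mathcal X(y)=r_0+\sup_{z\in\mathbb Z^d}\big(\mathcal X_0(\tau_z\omega)-|y-z|/100\big),$$
where $r_0$ is a large constant. This variable also has an exponential tail, and
$$\sup_{|M|\le K+1}\ \sup_{B_r(y)}|e_r(\cdot\,;M)|\le r^{-2\beta}\tag{3.4}$$
for $r\ge\mathcal X(y)$. From now on take $y=0$.

**Step 2: improvement of flatness.** We use compactness, following [AvL]. We claim that there are $\theta\in(0,\frac12)$ and $C_0$ such that the following holds whenever $r$ exceeds a constant and (3.4) holds at the scale $r$. If $|M'|\le K+\frac12$ and $u\in C^2(B_r)$ satisfies
$$|u|\le r^{2-\beta},\qquad |F(M'+D^2u,x)-\bar F(M')|\le r^{-2\beta},$$
then some quadratic polynomial $Q$ satisfies
$$\sup_{B_{\theta r}}|u-Q|\le\theta^2r^{2-\beta},\qquad |D^2Q|\le C_0r^{-\beta},\qquad \bar F(M'+D^2Q)=\bar F(M').$$

Suppose this fails along a sequence $r_n\to\infty$, with data $u_n,M_n$ and operators $F_n,\bar F_n$. Put $s_n=r_n^{-\beta}$ and
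$$U_n(x)=\frac{u_n(r_nx)}{s_nr_n^2},\qquad \zeta_n^N(x)=\frac{\phi_{r_n}(r_nx;M_n+s_nN)}{s_nr_n^2},$$
$$G_n(P,x)=\frac{F_n(M_n+s_nP,r_nx)-\bar F_n(M_n)}{s_n}.$$
For fixed $N$ and large $n$, we have $|\zeta_n^N|\le s_n$ in $B_1$, and
$$G_n(N+D^2\zeta_n^N,\cdot)=\frac{\bar F_n(M_n+s_nN)-\bar F_n(M_n)}{s_n}+\zeta_n^N.$$
Along a subsequence, the quotient converges to an operator $G(N)$ satisfying (A1), with $G(0)=0$.

Since $|a:D^2(U_n-\zeta_n^0)|\le2s_n$, the Krylov–Safonov estimate gives a locally uniform subsequential limit $U$ of $U_n$, with $|U|\le1$. By Lemma 2.2, $G(D^2U)=0$.

By the Evans–Krylov theorem, for suitable $\theta,C_0$ depending only on $d,\Lambda$, the second-order Taylor polynomial $Q$ of $U$ at $0$ satisfies
$$G(D^2Q)=0,\qquad |D^2Q|\le C_0/2,\qquad \sup_{B_\theta}|U-Q|\le\theta^2/2.$$
By ellipticity, adding $o(1)|x|^2$ to $Q$ achieves $\bar F_n(M_n+s_nD^2Q)=\bar F_n(M_n)$. Scaling back gives a contradiction.

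**Step 3: iteration.** Start with $u=\phi_R$ and apply Step 2 at the scales $\theta^kR\ge\mathcal X(0)$. At each step, replace $u$ by $u-Q$ and $M'$ by $M'+D^2Q$. The total change of $M'$ is at most $Cr_0^{-\beta}\le\frac12$, so the hypotheses persist. This proves (3.2).

If $R\ge\mathcal X(0)$, then (3.3) follows from (2.2) and from (3.2) with $r=\mathcal X(0)$. Otherwise, use $|\phi_R|\le CR^2\le C\mathcal X(0)^2$ in (2.2). ∎

## 4. Sensitivity and the universal rate

We first reduce the error to its fluctuations, as in [AL].

**Lemma 4.1.** Let $\theta\ge R^{-2}$. If $\phi_R(x)-\mathbb E\phi_R(x)=\mathcal O(R^2\theta)$ uniformly in $x$, then $e_R(x)=\mathcal O(\theta)$.

*Proof.* The function $\mathbb E\phi_R$ is periodic, and its Hessian is bounded by (3.3). So its oscillation is at most $C$. With $b=\mathbb Ee_R(0)$, we obtain $e_R(x)-b=\mathcal O(\theta)$.

For $S>R$, apply Lemma 2.1 to the equation (2.3) for $w=\phi_S-\phi_R$. The Green measure has mass $S^2$. Hence (2.5) with $q=d/(d-1)$ gives
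$$\big|S^{-2}w(0)-(1-R^2/S^2)b\big|\le C\Big(S^{-d}\int e^{-c|x|/S}|e_R-b|^d\,dx\Big)^{1/d}.$$
The right side has expectation at most $C\theta$. As $S\to\infty$, $S^{-2}w(0)\to0$ boundedly and almost surely. Thus $|b|\le C\theta$. ∎

It suffices to bound the fluctuations at $x=0$. Indeed, translating $F$ by a point of $[0,1]^d$ only increases $\ell$ by $\sqrt d$.

Fix $\omega$. In the rest of this section and in Section 5, let $a(x)$ be the element of least norm of
$$\partial_MF(M+D^2\phi_R(x),x)\subset\mathcal A.$$
This is an optimal control. Let $\mu$ be its Green measure from Lemma 2.1, and put $\mu_z=\mu(B_\ell(z))$.

Write $\phi_R^z$ and $F^z$ for the objects associated with $\omega^z$, and let $w=\phi_R-\phi_R^z$. The subgradient inequality and (3.3) give
$$R^{-2}w-a:D^2w\le(F-F^z)(M+D^2\phi_R^z,x)\le CY_z\mathbf 1_{B_\ell(z)},$$
where $Y_z=\mathcal X(z;\omega^z)^2=\mathcal O(1)$. The same field $a$ works for every $z$. So by (2.4), the quantity $W$ of Lemma 2.3 for $Z=\phi_R(0)$ satisfies
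$$W\le C\|Y_z\mu_z\|_{l^2(\mathbb Z^d)}.\tag{4.1}$$
We will bound $\mu$ pathwise, so its measurability in $\omega$ is irrelevant.

**Proof of the upper bound in Theorem 4.** Define $s<\infty$ by $1/s+1/q_0=(d-1)/d$. Since $d/(d-1)\le2$, Hölder's inequality and (2.5) give
$$W\le C\|Y_ze^{-c|z|/R}\|_{l^s}\,\|e^{c|z|/R}\mu_z\|_{l^{q_0}}=\mathcal O\big(R^{d/s}R^{2-d+d/q_0}\big)=\mathcal O(R).$$
Here Minkowski's inequality bounds the moments of the first factor. Lemmas 2.3 and 4.1 finish the proof. ∎

This also proves Theorem 1 for $d=2$.

## 5. The Green function of the optimal control

Let $d\ge3$, let $M$ not be a corner, and take $K\ge|M|+2$. We may assume $R\ge2\ell$.

Choose $A\in\partial\bar F(M)\subset\mathcal A$. The directional derivatives of $\bar F$ at $M$ vanish on $A^\perp$. By Dini's theorem, for each $\eta\in(0,1)$ there is $t\in(0,1]$ such that
$$\bar F(M+tN)\le\bar F(M)+\eta t\qquad\text{whenever }A:N=0,\ |N|\le1.\tag{5.1}$$
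By continuity, we can arrange that the same $A$ and $t$ work in a neighborhood of $M$. Only (5.1) is used below, so the uniformity in Theorem 1 will follow by a finite covering.

Decompose $a=\tau A+a^\perp$, with $a^\perp:A=0$. Then $\tau\in[\Lambda^{-1},\Lambda]$. Write $\|H\|_{(r)}=\sum_{k=0}^2r^k\|D^kH\|_\infty$. The next lemma says that $a^\perp$ is small when averaged against $\mu$.

**Lemma 5.1.** There is a constant $r_*$, depending also on $\eta$ and $t$, with the following property. If $\max(\mathcal X(y),r_*)\le r\le R$ and $H\in C_c^2(B_{r/2}(y);\mathbb S)$, then
$$\Big|\int a^\perp:H\,d\mu\Big|\le C(d)\,\eta\,\|H\|_{(r)}\,\mu(B_r(y)).$$

*Proof.* All balls are centered at $y$. Fix a unit matrix $N\perp A$. By (3.2), there is an affine function $\lambda$ such that
$$\xi=t^{-1}\big(\phi_R(\cdot\,;M)-\phi_r(\cdot\,;M+tN)\big)+\lambda$$
satisfies $0\le\xi\le\delta r^2$ in $B_r$, where $\delta=Ct^{-1}r^{-\beta}$. We take $r_*$ large enough that $\delta\le1$. The subgradient inequality gives
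$$t\,a:(N-D^2\xi)\le\bar F(M+tN)-\bar F(M)+e_r(\cdot\,;M+tN)-e_R(\cdot\,;M).$$
Therefore
$$a:N\le a:D^2\xi+\eta+\delta\quad\text{in }B_r.\tag{5.2}$$
By (2.4), every nonnegative $v\in C_c^2(B_r)$ satisfies
$$\int a:D^2v\,d\mu\le r^{-2}\int v\,d\mu.\tag{5.3}$$

Let $\kappa$ be a cutoff supported in $B_r$ and equal to $1$ on $B_{3r/4}$. By (5.2), $a:D^2\xi\ge-C$. Young's inequality then gives
$$a:D^2(\kappa^2\xi^2)\ge\kappa^2|D\xi|^2-C\delta r^2\mathbf 1_{B_r}.$$
So (5.3) yields
$$\int_{B_{3r/4}}|D\xi|^2\,d\mu\le C\delta r^2\mu(B_r).\tag{5.4}$$

Now let $0\le\chi\in C_c^2(B_{3r/4})$ with $\|\chi\|_{(r)}\le1$. We have
$$\chi\,a:D^2\xi=a:D^2(\chi\xi)-\xi\,a:D^2\chi-2aD\chi\cdot D\xi.$$
Combining this with (5.2)–(5.4) and the Cauchy–Schwarz inequality gives
$$\int\chi\,a:N\,d\mu\le(\eta+C\sqrt\delta)\,\mu(B_r)\le2\eta\,\mu(B_r),$$
provided $r_*$ is large.

Apply this to $\pm N$, for $N$ in an orthonormal basis of $A^\perp$. Each component of $H$ is a difference of two nonnegative functions in $C_c^2(B_{3r/4})$ of norm at most $C(d)\|H\|_{(r)}$. The lemma follows. ∎

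We now compare $\mu$ with the Green function of $A$. We need an exponent above $2$ in order to separate $\mu_z$ from $Y_z$ in (4.1). Put $q=5/2$ and $q'=5/3$. Let $\varpi_0(x)=(T+|x|)^b$, with parameters as follows.

| | $T$ | $b$ | $\Theta$ | $\Theta'$ |
|---|---|---|---|---|
| $d=3$ | $R$ | $1$ | $R^{6/5}$ | $R^{-7/10}$ |
| $d=4$ | $1$ | $2/5$ | $(\log R)^{2/5}$ | $(\log R)^{1/10}$ |
| $d\ge5$ | $1$ | $d/10+1/4$ | $1$ | $1$ |

Then $bq'<d$, $\Theta\Theta'=R^2\mathcal E(R)$, and direct computation gives
$$T^b+R^{b+2-d+d/q}+\big\|\varpi_0|x|^{2-d}e^{-c|x|/R}\big\|_{L^q(|x|>1)}\le C\Theta,\qquad \|\varpi_0^{-1}\|_{l^{10}(|z|\le R^2)}\le C\Theta'.\tag{5.5}$$
Finally, set $\rho(x)=\min\{R,\max(\mathcal X(x),r_*)\}$.

**Proposition 5.2.** If $\eta=\eta(d,\Lambda)$ is small enough, then almost surely
$$\|\varpi_0(z)\rho(z)^{-d}\mu_z\|_{l^q}\le C\rho(0)^b\,\Theta.$$

*Proof.* **Step 1: a covering.** Choose a maximal disjoint family of balls $B_{\rho_j/20}(y_j)$, where $\rho_j=\rho(y_j)$, and put $B^j=B_{\rho_j}(y_j)$. Since $\rho$ is $\frac1{100}$-Lipschitz, the balls $\frac18B^j$ cover $\mathbb R^d$. Each ball $2B^j$ meets a bounded number of the balls $2B^i$, all of comparable radius; we then write $i\sim j$.

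Take a partition of unity $\chi_j\in C_c^\infty(\frac12B^j)$ and smooth functions $\psi_j$ with $\mathbf 1_{B^j}\le\psi_j\le\mathbf 1_{2B^j}$. Choose both with $k$-th derivatives bounded by $C_k\rho_j^{-k}$.

The weight $\varpi(x)=(T+\rho(0)+|x|)^b$ is comparable to $\varpi_j:=\varpi(y_j)$ on $2B^j$. It satisfies $\varpi_0\le\varpi\le(2\rho(0))^b\varpi_0$. Define
$$m_j=\rho_j^{-d}\mu(B^j),\qquad S^q=\sum_j(\varpi_jm_j)^q\rho_j^d.$$
By (2.5), $S<\infty$. If $z\in\frac18B^j$, then $B_\ell(z)\subset B^j$, so $\mu_z\le Cm_j\rho(z)^d$. It therefore suffices to prove $S\le C\rho(0)^b\Theta$.

**Step 2: a dual problem.** Put $f_j=\varpi_j^qm_j^{q-1}$ and $f=\sum_jf_j\psi_j$. Then
$$\int f\,d\mu\ge S^q,\qquad \sum_j(f_j/\varpi_j)^{q'}\rho_j^d=S^q,\qquad \|f/\varpi\|_{q'}\le CS^{q-1}.$$
Let $v\ge0$ be the bounded solution of
$$\Lambda^{-1}R^{-2}v-A:D^2v=f.$$
It is smooth with bounded derivatives. Since $\tau\in[\Lambda^{-1},\Lambda]$,
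$$R^{-2}v-a:D^2v\ge\Lambda^{-1}f-a^\perp:D^2v.$$
Hence (2.4) gives
$$\Lambda^{-1}S^q\le v(0)+\sum_j\int a^\perp:(\chi_jD^2v)\,d\mu.\tag{5.6}$$

The kernel that produces $v$ from $f$ is at most $C|x|^{2-d}e^{-c|x|/R}$. Also $f_j\le\varpi_jS^{q-1}$, so $\sup_{B_1}f\le C\varpi(0)S^{q-1}$. By Hölder's inequality and (5.5),
$$v(0)\le C\rho(0)^b\,\Theta\,S^{q-1}.\tag{5.7}$$

**Step 3: absorption.** The map $f\mapsto D^2v$ is a Mikhlin multiplier, uniformly in $R$. Such multipliers are bounded on $L^{q'}$ with any Muckenhoupt $A_{q'}$ weight [KW]. Since $bq'<d$, the weight $(1+|x|)^{-bq'}$ belongs to this class. After a dilation we obtain
$$\|D^2v/\varpi\|_{q'}\le C\|f/\varpi\|_{q'},\qquad C=C(d,\Lambda).$$

Let $H_j=\|\chi_jD^2v\|_{(\rho_j)}$. Since $\rho_j\le R$, interior estimates for the constant-coefficient equation satisfied by $D^2v$ give
$$H_j\le C\Big(\rho_j^{-d}\int_{2B^j}|D^2v|^{q'}\Big)^{1/q'}+C\sum_{i\sim j}f_i.$$
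Consequently,
$$\sum_j(H_j/\varpi_j)^{q'}\rho_j^d\le C(d,\Lambda)S^q.$$

If $\rho_j<R$, Lemma 5.1 bounds the $j$-th term in (5.6) by $C\eta\,m_jH_j\rho_j^d$. By Hölder's inequality, these terms sum to at most $C(d,\Lambda)\eta S^q$.

If $\rho_j=R$, we bound the $j$-th term by $Cm_jH_jR^d$. For these indices, (2.5) gives $m_j\le CR^{2-d}e^{-c|y_j|/R}$, and the centers are $R/10$-separated. So these terms sum to at most
$$CR^{b+2-d+d/q}S^{q-1}\le C\Theta S^{q-1}.$$

Together with (5.7), this gives
$$S^q\le C(d,\Lambda)\eta S^q+C\rho(0)^b\Theta S^{q-1}.$$
Choose $\eta$ small and absorb the first term. ∎

**Proof of Theorem 1.** Constants may now depend on $t$, so that $\rho(z)=\mathcal O(1)$. Split the sum in (4.1) at $|z|=R^2$. On the inner part, use Proposition 5.2 and Hölder's inequality with $\frac12=\frac1q+\frac1{10}$. On the outer part, use (2.5). This gives
$$W\le C\rho(0)^b\Theta\,\big\|Y_z\rho(z)^d\varpi_0(z)^{-1}\big\|_{l^{10}(|z|\le R^2)}+CR^2\sum_{|z|>R^2}Y_ze^{-c|z|/R}.$$
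Products of a fixed number of $\mathcal O(1)$ variables are $\mathcal O(1)$. By Minkowski's inequality and (5.5),
$$W=\mathcal O(\Theta\Theta')=\mathcal O(R^2\mathcal E(R)).$$
Lemmas 2.3 and 4.1 finish the proof. ∎

## 6. Corners

### 6.1 Exact correctors

For a stationary field $h$, write $\langle h\rangle=\mathbb E\int_{[0,1]^d}h$.

We use Lin's one-sided Hessian estimate ([L]; [CC, Lemma 7.8]). It provides $\epsilon(d,\Lambda)>0$ such that, if $u\in C^2$ satisfies $\mathcal P^-(D^2u)\le h$ in $B=B_{8\sqrt d}$, then
$$\big|\{x\in[-\tfrac12,\tfrac12]^d: D^2u(x)\not\ge-\kappa I\}\big|\le C\kappa^{-\epsilon}\big(\|u\|_{L^\infty(B)}+\|h_+\|_{L^d(B)}\big)^\epsilon.$$
Suppose now that $\mathcal P^-(D^2u)\le h$ in $\mathbb R^d$, where $u=o(|x|^2)$, $D^2u$ is stationary, and $h$ is bounded, continuous and stationary. Rescaling and the ergodic theorem give
$$\langle\mathbf 1_{h<-d\Lambda\kappa}\rangle\le\langle\mathbf 1_{D^2u\not\ge-\kappa I}\rangle\le C\kappa^{-\epsilon}\langle h_+^d\rangle^{\epsilon/d}.\tag{6.1}$$

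Apply this to $u=\pm(\phi_R-\phi_S)$, with $h=|e_R|+|e_S|$. It shows that $D^2\phi_R$ is Cauchy in measure on $\Omega\times[0,1]^d$. By (3.3), there is a deterministic sequence $R_k\to\infty$ such that, almost surely,
$$\phi_{R_k}-\phi_{R_k}(0)-x\cdot D\phi_{R_k}(0)\to\phi\quad\text{in }C^2_{\rm loc}.$$
The limit $\phi=\phi(\cdot\,;M)$ has a stationary Hessian and satisfies
$$F(M+D^2\phi,x)=\bar F(M),\qquad |\phi(x)|\le C(\omega)(1+|x|)^{2-\beta}.\tag{6.2}$$
The growth bound follows by passing to the limit in (3.2) and comparing the affine approximations at successive dyadic scales.

### 6.2 Small perturbations of the corrector

Define
$$G_s(P,x)=\frac{F(M+D^2\phi(x)+sP,x)-\bar F(M)}s,\qquad h_s(N)=\frac{\bar F(M+sN)-\bar F(M)}s.$$
By convexity, both are nondecreasing in $s>0$. As $s\downarrow0$,
$$h_s(N)\downarrow h_0(N)=\max_{A\in\partial\bar F(M)}A:N.$$

**Lemma 6.1.** There is a deterministic sequence $r_n\to\infty$ such that the following holds almost surely. Let $w\in C^2$ satisfy $F(M+D^2\phi+D^2w,x)=\bar F(M)$ outside a bounded set. Suppose that, along a subsequence,
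$$\frac{w(r_nx)-c_n}{s_nr_n^2}\to U(x)\quad\text{locally uniformly in }\mathbb R^d\setminus\{0\},$$
where $c_n\in\mathbb R$ and $0<s_n\to0$. Then $h_0(D^2U)=0$ in $\mathbb R^d\setminus\{0\}$.

The amplitudes $s_n$ may tend to zero arbitrarily fast.

*Proof.* Fix $N$. Let $\psi_{s,R}$ be the bounded solution of
$$R^{-2}\psi=G_s(N+D^2\psi,x).$$
It is constructed by Perron's method for $\phi+s\psi$, with barriers $\phi\pm CsR^2|N|$. It is $C^2$ by (2.2), and it is unique, hence stationary, by (2.1).

Put $k_{s,R}=R^{-2}\psi_{s,R}$. By comparison, $k_{s,R}$ decreases to a limit $k_{0,R}$ as $s\downarrow0$. By the Krylov–Safonov estimate, the functions $k_{s,R}(R\,\cdot)$ are bounded in $C^\gamma(\mathbb R^d)$, uniformly in $s\ge0$ and $R$.

*The case $s>0$.* The function $u=\phi+s\psi_{s,R}-\phi_R(\cdot\,;M+sN)$ solves
$$R^{-2}u-a:D^2u=R^{-2}\phi+sh_s(N).$$
By (2.1) and (6.2), $R^{-2}u(x)\to sh_s(N)$ as $R\to\infty$. Hence $k_{s,R}(x)\to h_s(N)$ almost surely.

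*The case $s=0$.* For $s>0$, the function $u=s^{-1}\big(\phi+s\psi_{s,R}-\phi(\cdot\,;M+sN)\big)$ is subquadratic, has a stationary Hessian, and solves $a:D^2u=k_{s,R}-h_s(N)$. Apply (6.1) and let $s\downarrow0$. By Fatou's lemma, for every $\kappa>0$,
$$\langle\mathbf 1_{k_{0,R}<h_0(N)-\kappa}\rangle\le C\kappa^{-\epsilon}\big\langle(k_{0,R}-h_0(N))_+^d\big\rangle^{\epsilon/d}.$$
Since $k_{0,R}\le k_{s,R}$ for every $s>0$, the first case shows that the right side tends to zero as $R\to\infty$. Thus $\langle|k_{0,R}-h_0(N)|\rangle\to0$.

*Conclusion.* Stationarity, equicontinuity and a diagonal argument give a sequence $r_n$ such that, almost surely, $k_{s,r_n}(r_n\cdot)\to h_s(N)$ locally uniformly for all rational $N$ and all $s\in\{0,1,\frac12,\frac13,\dots\}$. By monotonicity in $s$,
$$\zeta_n:=k_{s_n,r_n}(r_n\cdot)-h_0(N)\to0$$
locally uniformly, for every sequence $s_n\to0$. Apply Lemma 2.2 with $G_n(P,x)=G_{s_n}(P,r_nx)$. ∎

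Let $\Omega_0$ be a set of full measure on which the convergence of the $\phi_{R_k}$, (6.2) and Lemma 6.1 all hold.

### 6.3 Local changes of the environment

**Lemma 6.2.** Let $M$ be a corner, and let $\omega,\omega'\in\Omega_0$ agree outside $B_L$. There is an affine function $\lambda$ such that $w=\phi(\cdot,\omega')-\phi(\cdot,\omega)-\lambda$ is bounded, has a zero on every sphere $\partial B_r$ with $r\ge L+\ell$, and satisfies
$$|w(x)|\le C\Big(\frac{L+\ell}{|x|}\Big)^c\sup|w|.$$

*Proof.* **Step 1: a limit at infinity.** The function $w_k=\phi_{R_k}(\cdot,\omega')-\phi_{R_k}(\cdot,\omega)$ solves $R_k^{-2}w_k=a:D^2w_k$ outside $B_{L+\ell}$. It tends to zero at infinity by (2.1). So $|w_k|$ attains its maximum at some $x_k\in\overline B_{L+\ell}$, where $Dw_k(x_k)=0$.

The Hessians of $w_k$ converge locally uniformly. Hence a subsequence of $w_k-w_k(x_k)$ converges to a function $w$ of one sign. This $w$ differs from $\phi(\cdot,\omega')-\phi(\cdot,\omega)$ by an affine function. It is subquadratic and solves $a:D^2w=0$ outside $B_{L+\ell}$.

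It follows that $w$ has a limit $w_\infty\in[-\infty,\infty]$ at infinity. Indeed, suppose $w\le0$ and $w_\infty:=\limsup w$ is finite. Harnack's inequality for $w_\infty+\varepsilon-w$, with $\varepsilon\downarrow0$, gives uniform convergence along a sequence of spheres. The minimum principle between those spheres gives the limit.

Write $\overline m(r)$ and $\underline m(r)$ for the maximum and minimum of $w$ on $\partial B_r$.

**Step 2: $w_\infty$ is finite and is attained on every sphere of radius at least $L+\ell$.** Suppose not. After possibly exchanging $\omega,\omega'$ and changing the sign of $w$, we have $\underline m(\hat r)>w_\infty$ for some $\hat r\ge L+\ell$. Then $w\ge w_\infty$ outside $B_{\hat r}$.

For large $r$ we have $\underline m(2r)<\underline m(\hat r)$, and the maximum principle gives
$$w\le\overline m(r)\ \text{ on }\{|x|\ge r\},\qquad w\ge\underline m(2r)\ \text{ on }\{\hat r\le|x|\le2r\}.$$
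The number $D(r)=\overline m(r)-\underline m(2r)$ is positive by the strong maximum principle, and $D(r)=o(r^2)$. Define
$$U_n(x)=\frac{w(r_nx)-\underline m(2r_n)}{D(r_n)}.$$
Then $U_n\ge0$ for $\hat r/r_n\le|x|\le2$, and $U_n\le1$ for $|x|\ge1$. Also $\max_{\partial B_1}U_n=1$ and $\min_{\partial B_2}U_n=0$.

By Harnack's inequality for $U_n$ and $1-U_n$, and by the Hölder estimate, a subsequence converges locally uniformly in $\mathbb R^d\setminus\{0\}$ to a nonconstant function $U$.

Apply Lemma 6.1 to $(\omega,w)$ and to $(\omega',-w)$. This gives $h_0(D^2U)=0$ and $h_0(-D^2U)=0$. Therefore
$$A:D^2U=0\quad\text{in }\mathbb R^d\setminus\{0\},\qquad\text{for every }A\in\partial\bar F(M).$$

Since $U\ge0$ near the origin, Bôcher's theorem shows that $U-c_A\Gamma_A$ extends smoothly across the origin for some constant $c_A$. Here $\Gamma_A=(x\cdot A^{-1}x)^{(2-d)/2}$ if $d\ge3$, and $\Gamma_A=-\log(x\cdot A^{-1}x)$ if $d=2$.

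Choose non-proportional $A,B\in\partial\bar F(M)$. By homogeneity, $c_A\Gamma_A-c_B\Gamma_B$ can be continuous at $0$ only if $c_A=c_B=0$. So $U$ is an entire $A$-harmonic function. It is bounded above, hence constant. This is a contradiction.

**Step 3: decay.** Subtract $w_\infty$ from $w$. For $r\ge L+\ell$ we have $\overline m(r)\ge0$, so $\overline m(r)-w\ge0$ outside $B_r$. This function takes the value $\overline m(r)$ somewhere on $\partial B_{2r}$. Harnack's inequality gives $\overline m(2r)\le(1-c)\overline m(r)$. The same argument applies to $-w$, and iteration gives the decay. ∎

### 6.4 Proof of Theorem 2

Put $S_R=\operatorname{ess\,sup}_\omega\sup_xe_R$. By (2.1) and (2.3), $S_R$ is nonincreasing in $R$. Suppose that its limit $\delta$ is positive. We derive a contradiction by inserting an atypical patch into a typical environment.

**Step 1: the patch.** For each integer $L$, the event $E_L=\{\max_{[0,1]^d}e_L>\delta-1/L\}$ has positive probability by stationarity. Sample $\tilde\omega^L$ from $\mathbb P(\cdot\mid E_L)$, independently of $\omega$. Let $\omega^L$ equal $\tilde\omega^L$ in $B_L$ and $\omega$ elsewhere.

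The laws of $\omega^L$ and $\tilde\omega^L$ are absolutely continuous with respect to $\mathbb P$. So we may fix a realization such that $\omega$ and all the $\omega^L$ lie in $\Omega_0$, and $e_r(\cdot,\tilde\omega^L)\le S_r$ for all integers $r,L$.

Let $u_L(x)=e_L(Lx,\tilde\omega^L)$. These functions are bounded and equicontinuous. Any subsequential limit $u$ satisfies $u\le\delta$ and $u(0)=\delta$.

Rescale (2.3) with $R=L$, then let $L\to\infty$ and afterwards $r\to\infty$. This gives $u-\mathcal P^+(D^2u)\le\delta$ in the viscosity sense. By the strong maximum principle, $u\equiv\delta$. Thus $u_L\to\delta$ locally uniformly.

**Step 2: its effect on the corrector.** Let $w_L$ be given by Lemma 6.2 for the pair $\omega,\omega^L$. Put
$$\sigma_L=\max(1,L^{-2}\sup|w_L|),\qquad V_L(x)=\frac{w_L(Lx)}{\sigma_LL^2},\qquad \Phi_L(x)=\frac{\phi(Lx,\omega)}{\sigma_LL^2}.$$
By (6.2), $\Phi_L\to0$ locally uniformly. Subtracting the relevant equations gives, with a different field $a$ in each line,
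$$\begin{aligned}|a:D^2(V_L+\Phi_L)|&\le C&&\text{in }\mathbb R^d,\\ a:D^2V_L&=0&&\text{for }|x|>1+\ell/L,\\ a:D^2(V_L+\Phi_L-u_L/\sigma_L)&=-u_L/\sigma_L&&\text{for }|x|<1-\ell/L.\end{aligned}$$

By the first line and the decay in Lemma 6.2, along a subsequence $V_L\to V$ uniformly on $\mathbb R^d$ and $\sigma_L\to\sigma\in[1,\infty]$. The limit $V$ tends to zero at infinity and has a zero on $\partial B_2$. In the viscosity sense,
$$\mathcal P^-(D^2V)\le C\ \text{ in }\mathbb R^d,\qquad \mathcal P^-(D^2V)\le0\ \text{ outside }\overline B_1,\qquad \mathcal P^-(D^2V)\le-\delta/\sigma\ \text{ in }B_1.$$

Hence $\mathcal P^-(D^2V)\le f$ for continuous functions $f\ge0$ of arbitrarily small $L^d$ norm. By the ABP estimate, $V-Q$ has no strict local minimum when $Q$ is quadratic with $\mathcal P^-(D^2Q)>0$. That is, $\mathcal P^-(D^2V)\le0$ in all of $\mathbb R^d$.

The minimum principle gives $V\ge0$. Since $V$ has a zero, the strong minimum principle gives $V\equiv0$. If $\sigma<\infty$, this contradicts the inequality in $B_1$. If $\sigma=\infty$, it contradicts $\sup|V_L|=1$ for large $L$.

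Thus $\lim S_R\le0$. In this subsection convexity entered only through Lemma 6.2, whose conclusion is symmetric under $w\mapsto-w$. Reversing signs therefore gives $\lim_R\operatorname{ess\,inf}_\omega\inf_xe_R\ge0$. ∎

## 7. Consequences and sharpness

**Proof of Corollary 3.** If $F_{\omega_0}(M)=\bar F(M)$ almost surely, then $\phi_R\equiv0$.

Otherwise, up to a sign, $F_{\omega_0}(M)-\bar F(M)\ge\delta$ with positive probability, for some $\delta>0$. For each $R$, this inequality then holds at all sites of $B_{R^2+\ell}$ with positive probability. Since
$$R^{-2}\phi_R-a:D^2\phi_R=F(M,x)-\bar F(M),$$
(2.1) gives $e_R(0)\ge\delta-Ce^{-cR}$ on that event. By Theorem 2, $M$ is not a corner, and Theorem 1 applies. ∎

**Sharpness of $\mathcal E$.** Let $\chi(x)=\prod_i(1-|x_i|)_+$ and $f=\sum_z\omega_z\chi(\cdot-z)$. Take $F=\operatorname{tr}M+f(x)$, with independent uniform signs $\omega_z$. If $\Gamma_R$ is the kernel of $(R^{-2}-\Delta)^{-1}$, then
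$$\operatorname{Var}e_R(0)=R^{-4}\sum_z(\Gamma_R*\chi)(z)^2\ge cR^{-4}\sum_{1\le|z|\le R}|z|^{4-2d}\ge c\,\mathcal E(R)^2.$$

**Proof of the second assertion of Theorem 4.** Given $\theta>1$, choose $\kappa\in(0,1)$ with $\kappa>2-\theta$. Take $\Lambda$ with $\Lambda(1-\kappa)>d$, and take $\ell=d$. For a given large $R$, consider $F=\mathcal P^+(M)+f(x)$ at $M=0$, where $f$ is as above and the $\omega_z$ are Bernoulli with parameter $R^{-2d}$.

The function $u_S=\phi_S+S^2\bar F(0)$ is nonnegative and solves $S^{-2}u_S-\mathcal P^+(D^2u_S)=f$. By Lemma 2.1 with $q=d/(d-1)$,
$$\bar F(0)=\lim_{S\to\infty}S^{-2}\mathbb Eu_S(0)\le C\sup_x\|f(x)\|_{L^d(\mathbb P)}\le CR^{-2}.$$

Let $J(x)=(1+|x|^2)^{1/2}$. Testing $\mathcal P^+$ with $a=I+(\Lambda-1)x\otimes x/|x|^2$ gives
$$\mathcal P^+(-D^2J^\kappa)\ge\kappa J^{\kappa-2}\Big(\Lambda(2-\kappa)\frac{|x|^2}{J^2}-\Lambda-d+1\Big)\ge cJ^{\kappa-2}-C\mathbf 1_{B_{r_1}}$$
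for a fixed $r_1$. So for small constants $c_1,c_2$, the function $v=c_1\big((c_2R)^\kappa-J^\kappa\big)$ satisfies
$$R^{-2}v-\mathcal P^+(D^2v)\le\mathbf 1_{B_{r_1}}\quad\text{in }\{v>0\}.$$

With probability at least $R^{-C}$, we have $f=1$ on $B_{r_1}$. On this event $u_R\ge v$, so $e_R(0)\ge cR^{\kappa-2}$. Therefore $\|e_R(0)\|_p\ge cR^{\kappa-2-C/p}$. For a large fixed $p$, this is not bounded by a constant times $R^{-\theta}$. ∎

**Proof of Corollary 5.** Extend $\bar u$ to a compactly supported $C^{2,\theta}$ function, and put $M(y)=D^2\bar u(\varepsilon y)$. Let $\psi$ be the bounded solution of
$$R^{-2}\psi=F(M(y)+D^2\psi,y)-\bar F(M(y)).$$
Then $|\psi|\le CR^2$. For each $y$, applying (2.1) to $\pm\big(\psi-\phi_R(\cdot\,;M(y))\big)$ gives
$$|R^{-2}\psi(y)-e_R(y;M(y))|\le C(\varepsilon R)^\theta.$$

The function $\bar u+\varepsilon^2\psi(\cdot/\varepsilon)$ solves the equation of $u^\varepsilon$ up to the error $R^{-2}\psi(\cdot/\varepsilon)$. For $R\le1/\varepsilon$, the ABP estimate yields
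$$\sup_U|u^\varepsilon-\bar u|\le C(\varepsilon R)^\theta+C\Big(\int_U|e_R(x/\varepsilon;D^2\bar u(x))|^d\,dx\Big)^{1/d}.$$
Use Minkowski's inequality, and then either Theorem 4 with $R=\varepsilon^{-\theta/(1+\theta)}$ or Theorem 1. ∎
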